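\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{crl}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\csy}{\mathrm{csy}}
\newcommand{\hh}{\widehat h}
\newcommand{\tH}{\widetilde H}
\newcommand{\sm}{\setminus}

\title{Coboundary expansion without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every matroid complex is a coboundary expander, over every abelian group. Its normalized $k$-th Cheeger constant is at least $2^{-k}/O(k+1)$, whatever the rank and the size of the ground set, and is at least $1-o(1)$ when the rank is much larger than $(k+2)^2$. In the top dimension our bound is optimal up to a factor of $2$. We also prove that every geometric lattice, weighted by its bases, has Cheeger constants bounded below in terms of its rank. Earlier results of this kind assumed a transitive automorphism group. One of our two tools is a Bochner type inequality, by which positive Forman curvature implies coboundary expansion with arbitrary coefficients. It applies to independence complexes of all bounded degree graphs. Addressing a question of Kozlov and Meshulam, we use it to determine the order of the Cheeger constants of square chessboard complexes and of matching complexes in the lower half of their vanishing range.
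\end{abstract}

\maketitle

\section{Introduction}

A vanishing theorem says that a cochain whose coboundary is zero is itself a coboundary. Coboundary expansion, introduced by Linial, Meshulam and Wallach \cite{LiM,MW} and by Gromov \cite{Gr}, is the stable form of this statement: a cochain whose coboundary is small should be close to a coboundary. Topological combinatorics has many vanishing theorems, among them those for matroids \cite{Bj}, geometric lattices \cite{Fo}, chessboard and matching complexes \cite{BLVZ} and independence complexes \cite{Me}. Kozlov and Meshulam \cite[Sections 3.3 and 7]{KM} asked whether theorems of this kind come with strong lower bounds on the Cheeger constants.

The standard way to obtain such a bound is to average a chain contraction over a large automorphism group. This works for complete multipartite complexes \cite{Gr,DK}, for spherical buildings and basis-transitive matroids \cite{Gr,LMM}, and for homogeneous geometric lattices \cite{KM,DD}; see \cite{KO,TT} for further developments. For a general matroid, expansion in dimension $0$ follows from the spectral results of Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}. In higher dimensions a spectral gap does not imply expansion over $\Z_2$ \cite{GW}, and the local-to-global theorems of \cite{EK,DD} assume the expansion of links. For $k\ge1$ we know of no earlier lower bound that depends only on the rank of the matroid, even for graphic matroids. This paper gives two methods that need no symmetry. We first fix the notation.

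\subsection{Cochains and norms}
Let $X$ be a finite simplicial complex and let $X(k)$ be its set of $k$-simplices, with $X(-1)=\{\emptyset\}$. We write $\sigma+v$ and $\sigma-v$ for adding and removing a vertex. The degree of $\tau\in X(k)$ is the number of $(k+1)$-simplices that contain it. Chains are oriented, integral and augmented, and a simplex with a repeated vertex is zero. Cochains take values in a fixed nonzero abelian group $A$. \emph{All our lower bounds hold for every $A$}. In the upper bounds we take $A=\Z_2$.

A {\bf weight} is a positive function $w$ on the simplices of $X$, extended by zero to all other sets. The {\bf norm} and the {\bf cosystolic norm} of $\phi\in C^k(X)$ are
\[
\|\phi\|=\sum_{\tau\in\supp\phi}w(\tau),\qquad
\|\phi\|_\csy=\min_{\psi\in C^{k-1}(X)}\|\phi-d\psi\|.
\]

\subsection{Cheeger constants}
For $0\le k<\dim X$ the {\bf $k$-th Cheeger constant} is
\[
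h^k(X;w)=\min\big\{\|d\phi\|/\|\phi\|_\csy:\ \phi\in C^k(X)\sm B^k(X)\big\}.
\]
For $w\equiv1$ we write $h^k(X)$, as in \cite{KM}. Suppose that all facets of $X$ have $r$ vertices, and let $N(\sigma)$ be the number of facets that contain $\sigma$. Rescaling $N$ to a probability measure on each $X(j)$ gives the usual {\bf normalized Cheeger constant}
\begin{equation}\label{e:norm}
\hh^k(X)=\frac{k+2}{r-k-1}\,h^k(X;N).
\end{equation}
Throughout the paper, $m=k+2$.

The paper is organized as follows. Section \ref{s:tools} recalls the method of cones and proves
\begin{itemize}
\item A Bochner type inequality: if $\tH^k(X)=0$ and all $(k+1)$-simplices have Forman curvature at least $\kappa>0$, then $h^k(X;w)\ge\kappa/(k+2)$ (Theorem \ref{t:boch}).
\end{itemize}
Section \ref{s:mat} contains the main result, Theorem \ref{t:mat}. For every matroid $M$ of rank $r$ and all $0\le k\le r-2$ it gives
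\begin{itemize}
\item The rank-free bound $\hh^k(M)\ge 1/(9(k+2)2^{k+2})$.
\item The bound $\hh^{r-2}(M)\ge r/(2^r-1)$, which is optimal up to a factor of $2$.
\item The bound $\hh^k(M)\ge1-(k+3)/\sqrt{r-k-1}$, in which the constant $1$ is optimal.
\end{itemize}
In Section \ref{s:lat} we remove the homogeneity assumption from \cite[Theorem 3.8]{KM}, obtaining
\begin{itemize}
\item A lower bound in terms of the rank for all geometric lattices, weighted by their bases (Theorem \ref{t:lat}).
\end{itemize}
Section \ref{s:ind} deals with independence complexes and includes
\begin{itemize}
\item The inequality $h^k(\Ind G)\ge n/(k+2)-2\Delta$ for graphs with $n$ vertices and maximal degree $\Delta$ (Theorem \ref{t:ind}).
\item Lower bounds for chessboard and matching complexes in their whole vanishing range (Theorem \ref{t:chess}). For square boards and for matchings they have the optimal order in the lower half of that range. In the upper half we do not determine the order.
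\end{itemize}
Section \ref{s:conc} lists what remains open.

\section{General Tools}\label{s:tools}

\subsection{Lower bounds via random cones}
A {\bf $k$-cone} on $X$ is a family of homomorphisms $c:C_j(X)\to C_{j+1}(X)$, $-1\le j\le k$, such that $\partial c+c\partial=\mathrm{Id}$. The next lemma is the weighted form of \cite[Theorem 2.5]{KM}. The idea goes back to \cite{Gr,LMM}.

\begin{lemma}\label{l:cone}
Let $c$ be a random $k$-cone such that for all $\sigma\in X(k+1)$
\begin{equation}\label{e:load}
\sum_{\tau\in X(k)}w(\tau)\Pr[\sigma\in\supp c(\tau)]\le\Lambda\, w(\sigma).
\end{equation}
Then $h^k(X;w)\ge1/\Lambda$. In particular $\tH^k(X)=0$.
\end{lemma}

\begin{proof}
Let $\phi\in C^k(X)$ and put $\psi=\phi\circ c\in C^{k-1}(X)$. Then $(\phi-d\psi)(\tau)=d\phi(c(\tau))$, which is zero unless $\supp c(\tau)$ meets $\supp d\phi$. Hence $\|\phi\|_\csy\le E\|\phi-d\psi\|\le\Lambda\|d\phi\|$.
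\end{proof}

We call the left side of \eqref{e:load} the {\bf load} of $\sigma$.

\subsection{Lower bounds via curvature}
For a simplex $\rho$ and a vertex $v$ put $q(\rho,v)=w(\rho+v)/w(\rho)$ if $v\notin\rho$, and $q(\rho,v)=0$ if $v\in\rho$.

\begin{df}
The {\bf curvature} of a nonempty simplex $\sigma$ is
\begin{equation}\label{e:curv}
\kappa(\sigma)=\sum_{u\notin\sigma}q(\sigma,u)+\sum_{v\in\sigma}q(\sigma-v,v)
-\sum_{v\in\sigma}\sum_{u\notin\sigma}\big|q(\sigma,u)-q(\sigma-v,u)\big|.
\end{equation}
\end{df}

This is the margin of diagonal dominance of the weighted Hodge Laplacian. For $w\equiv1$ it is the curvature of Forman \cite{For}, who showed that its positivity forces real cohomology to vanish. There is no Laplacian to invert over a general group $A$. We replace it by local corrections that are rounded with a common threshold.

\begin{theorem}\label{t:boch}
Let $k\ge-1$ and suppose that $\kappa(\sigma)\ge\kappa>0$ for all $\sigma\in X(k+1)$. Then every $(k+1)$-cocycle $z$ has the form $d\psi$ with $\|\psi\|\le m\|z\|/\kappa$. Consequently $\tH^{k+1}(X)=0$. If moreover $k\ge0$ and $\tH^k(X)=0$, then
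\[
h^k(X;w)\ge\frac{\kappa}{k+2}.
\]
\end{theorem}

\begin{proof}
Let $z\ne0$ be a cocycle, extended by zero to tuples that are not simplices. Put $\epsilon(\sigma)=1$ if $z(\sigma)\ne0$, and $\epsilon(\sigma)=0$ otherwise. Fix a vertex $v$ and $t>0$. Let $\chi(\rho)=1$ if $q(\rho,v)>t$ and $\chi(\rho)=0$ otherwise, and define $\psi_{v,t}\in C^k(X)$ by
\[
\psi_{v,t}(\rho)=\chi(\rho)\,z([v,\rho]).
\]
Let $\sigma\in X(k+1)$ have faces $\sigma_0,\dots,\sigma_{k+1}$. If $v\in\sigma$, then
\[
(z-d\psi_{v,t})(\sigma)=\big(1-\chi(\sigma-v)\big)z(\sigma).
\]
Suppose that $v\notin\sigma$. If $\chi(\sigma)=1$ then $\sigma+v\in X$, and the cocycle condition gives $z(\sigma)=\sum_i(-1)^iz([v,\sigma_i])$. Therefore, whatever the value of $\chi(\sigma)$,
\[
(z-d\psi_{v,t})(\sigma)=\big(1-\chi(\sigma)\big)z(\sigma)
+\sum_i(-1)^i\big(\chi(\sigma)-\chi(\sigma_i)\big)z([v,\sigma_i]).
\]
The two formulas imply
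\begin{align*}
\|z-d\psi_{v,t}\|-\|z\|\le{}&-\sum_{\sigma\not\ni v}w(\sigma)\epsilon(\sigma)\chi(\sigma)
-\sum_{\sigma\ni v}w(\sigma)\epsilon(\sigma)\chi(\sigma-v)\\
&+\sum_{\sigma\not\ni v}\sum_{u\in\sigma}w(\sigma)\,\epsilon(\sigma-u+v)\,
\big|\chi(\sigma)-\chi(\sigma-u)\big|.
\end{align*}
Integrate over $t>0$ and sum over $v$. The integral of $\chi(\rho)$ is $q(\rho,v)$, and that of $|\chi(\sigma)-\chi(\sigma-u)|$ is $|q(\sigma,v)-q(\sigma-u,v)|$. In a nonzero term of the last sum, $\sigma'=\sigma-u+v$ is a simplex, and
\[
w(\sigma)\big|q(\sigma,v)-q(\sigma-u,v)\big|
=\Big|w(\sigma\cup\sigma')-\frac{w(\sigma)w(\sigma')}{w(\sigma\cap\sigma')}\Big|
=w(\sigma')\big|q(\sigma',u)-q(\sigma'-v,u)\big|.
\]
Collecting that sum according to $\sigma'$, we obtain
\begin{equation}\label{e:gain}
\sum_v\int_0^\infty\big(\|z-d\psi_{v,t}\|-\|z\|\big)\,dt
\le-\sum_\sigma w(\sigma)\epsilon(\sigma)\kappa(\sigma)\le-\kappa\|z\|.
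\end{equation}
On the other hand,
\begin{equation}\label{e:cost}
\sum_v\int_0^\infty\|\psi_{v,t}\|\,dt=\sum_{\rho\in X(k)}\sum_{v\notin\rho}w(\rho+v)\,\epsilon(\rho+v)=m\|z\|.
\end{equation}
Both integrands vanish when $\psi_{v,t}=0$, and \eqref{e:cost} is positive. Hence there are $v,t$ with $\psi_{v,t}\ne0$ and
\[
\|z-d\psi_{v,t}\|+\frac\kappa m\|\psi_{v,t}\|\le\|z\|.
\]
The cochain $z-d\psi_{v,t}$ is a cocycle of strictly smaller norm. The norm takes finitely many values, so the first assertion follows by induction on $\|z\|$.

Finally let $\tH^k(X)=0$ and apply the first assertion to $z=d\phi$. Then $\phi-\psi$ is a cocycle, hence a coboundary, and $\|\phi\|_\csy\le\|\psi\|\le m\|d\phi\|/\kappa$.
\end{proof}

For the simplex on $n$ vertices and $w\equiv1$ we have $\kappa=n$. The theorem then reduces to the sharp inequality $h^k\ge n/(k+2)$ of \cite{MW,Gr}.

\section{Expansion of Matroids}\label{s:mat}

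Let $M$ be a matroid of rank $r$ on a finite set $E$, identified with its complex of independent sets. Let $\cl$ denote its closure operator. The number $N(\rho)$ of bases containing an independent set $\rho$ depends only on $\cl(\rho)$. Following \cite{FM}, $M$ is {\bf balanced} if in every minor the events that two distinct elements belong to a uniformly random basis are nonpositively correlated. Regular matroids, and in particular graphic ones, are balanced \cite{FM}.

\begin{theorem}\label{t:mat}
Let $M$ be any matroid of rank $r$, let $0\le k\le r-2$, and put $m=k+2$ and $s=r-k-1$. Then
\begin{enumerate}
\item[(i)] $\displaystyle \hh^k(M)\ge\frac{m}{s(2^m-1)}$.
\item[(ii)] $\displaystyle \hh^k(M)\ge1-\frac{m+1}{\sqrt s}$. If $M$ is balanced, then $\displaystyle \hh^k(M)\ge\frac{r-2m}{s}$.
\item[(iii)] $\displaystyle \hh^k(M)\ge\frac1{9m2^m}$.
\end{enumerate}
\end{theorem}

\subsection{The greedy cone}
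For part (i) we use the contraction that underlies the lexicographic shelling of $M$ (see \cite{Bj}). The symmetry group is replaced by a uniformly random order on $E$. This order ignores how often an element occurs in a basis, and yet it overloads no simplex. We need one counting fact.

\begin{claim}\label{c:exch}
If $\rho+v$ is independent and $v\notin\rho$, then $N(\rho)\le|E\sm\cl(\rho)|\cdot N(\rho+v)$.
\end{claim}

\begin{proof}
Let $B\supset\rho$ be a basis. If $v\in B$, put $u=v$. Otherwise the circuit in $B+v$ is not contained in $\rho+v$, so there is $u\in B\sm\rho$ such that $B-u+v$ is a basis. In both cases $B-u+v$ is a basis containing $\rho+v$, and $u\notin\cl(\rho)$. The pair $(B-u+v,u)$ determines $B$.
\end{proof}

Fix a linear order on $E$. For an independent set $\tau$ with $|\tau|<r$, let $e(\tau)$ be the first element of $E\sm\cl(\tau)$. Define recursively
\[
c(\emptyset)=[e(\emptyset)],\qquad c(\tau)=\big[e(\tau),\ \tau-c(\partial\tau)\big],
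\]
where $[e,\gamma]$ is obtained by prefixing $e$ to every simplex of the chain $\gamma$.

\begin{claim}\label{c:greedy}
This defines a $k$-cone on $M$. Every simplex in $\supp c(\tau)$ has the form
\begin{equation}\label{e:form}
\rho_0\cup\{e(\rho_0),\dots,e(\rho_j)\},
\end{equation}
where $j\ge0$, the chain $\rho_0\subset\dots\subset\rho_j=\tau$ adds one element at each step, and $e(\rho_{i-1})\in\cl(\rho_i)$ for $1\le i\le j$.
\end{claim}

\begin{proof}
We argue by induction on $|\tau|$. Let $\tau'=\tau-u$ and $\sigma'\in\supp c(\tau')$. By induction, $\sigma'$ consists of $e(\tau')$ and elements of $\cl(\tau')$. If $e(\tau')\notin\cl(\tau)$, then $e(\tau')=e(\tau)$ and $[e(\tau),\sigma']=0$. Otherwise $\sigma'\subset\cl(\tau)$, so $\sigma'+e(\tau)$ is independent and has the form \eqref{e:form}. The remaining simplex $\tau+e(\tau)$ has this form with $j=0$. Finally, $\gamma=\tau-c(\partial\tau)$ is a cycle by induction, so $\partial[e(\tau),\gamma]=\gamma$.
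\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mat}(i)]
Choose the order uniformly at random and fix $\sigma\in M(k+1)$. Suppose that $\sigma\in\supp c(\tau)$, write $\sigma$ as in \eqref{e:form}, and put $v_i=e(\rho_i)$ and $F_i=\cl(\rho_i)$. The elements $v_0,\dots,v_j$ are distinct and lie outside $\rho_0$. Comparing ranks gives
\[
\rho_0=\sigma\sm\{v_0,\dots,v_j\},\qquad F_i=\cl(\rho_0\cup\{v_0,\dots,v_{i-1}\}).
\]
Thus the sequence $(v_0,\dots,v_j)$ of distinct elements of $\sigma$ determines $\rho_0$ and the flats $F_i$. For a given sequence we note three facts.
\begin{itemize}
\item The set $\tau$ is obtained from $\rho_0$ by adding one element of each $F_i\sm F_{i-1}$, $1\le i\le j$.
\item Since $\cl(\tau)=F_j=\cl(\sigma-v_j)$, Claim \ref{c:exch} gives $N(\tau)\le|E\sm F_j|\,N(\sigma)$.
\item For each $i$, the element $v_i$ is first in $E\sm F_i$. These sets decrease and $v_{i-1}\notin E\sm F_i$, so this event has probability $\prod_{i=0}^j|E\sm F_i|^{-1}$.
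\end{itemize}
It follows that the load of $\sigma$ for the weight $N$ is at most
\begin{equation}\label{e:walk}
N(\sigma)\sum_{(v_0,\dots,v_j)}\ \prod_{i=1}^j\frac{|F_i\sm F_{i-1}|}{|E\sm F_{i-1}|}.
\end{equation}
Fix the nonempty set $S=\{v_0,\dots,v_j\}\subset\sigma$. Consider the random walk that starts at $F_0=\cl(\sigma\sm S)$ and moves from a flat $F$ to $\cl(F+u)$, where $u$ is uniform in $E\sm F$. The product in \eqref{e:walk} is the probability that its first $j$ steps lead to $F_1,\dots,F_j$. As $\sigma$ is independent, different orderings of $S$ give different chains of flats. So the orderings of $S$ contribute at most $1$ to the sum.

There are $2^m-1$ choices of $S$. Lemma \ref{l:cone} therefore gives
\begin{equation}\label{e:main}
h^k(M;N)\ge\frac1{2^m-1},
\end{equation}
and (i) follows from \eqref{e:norm}.
\end{proof}

For the unweighted constant of \cite{KM} we obtain the following.

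\begin{crl}\label{c:count}
If every $k$-simplex of $M$ has degree at least $g$, then $h^k(M)\ge g/(2^{k+2}-1)$.
\end{crl}

\begin{proof}
Apply \eqref{e:main} to the truncation of $M$ to rank $m$. There $N=1$ on the $(k+1)$-simplices and $N\ge g$ on the $k$-simplices.
\end{proof}

\subsection{The curvature of a matroid}
We use the theorem that the basis generating polynomial $\sum_B\prod_{u\in B}x_u$ of a matroid is log-concave on the positive orthant \cite{AOV}; see also \cite{BH}.

\begin{claim}\label{c:infl}
Let $B$ be a uniformly random basis of a matroid of rank $s$, and let $v$ be an element that is not a loop. Then
\[
\sum_{u\ne v}\big|\Pr[u\in B\mid v\in B]-\Pr[u\in B]\big|\le\sqrt s.
\]
If the matroid is balanced, the sum is at most $1$.
\end{claim}

\begin{proof}
Delete the loops. Put $p_u=\Pr[u\in B]$ and $P=\operatorname{diag}(p_u)$. Let $K$ be the matrix with $K_{uu}=p_u^2$ and $K_{uv}=p_up_v-\Pr[u,v\in B]$ for $u\ne v$. The Hessian of the logarithm of the generating polynomial at $(1,\dots,1)$ is $-K$, so $K\succeq0$. The covariance matrix of the indicator vector of $B$ is $P-K$, so $K\preceq P$. Hence the eigenvalues of $P^{-1/2}KP^{-1/2}$ lie in $[0,1]$, and $KP^{-1}K\preceq K$. The diagonal entry at $v$ gives $\sum_uK_{uv}^2/p_u\le p_v^2$. Since $\sum_up_u=s$, the Cauchy--Schwarz inequality yields
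\[
\sum_{u\ne v}\frac{|K_{uv}|}{p_v}\le\sqrt s,
\]
which is the first assertion. In the balanced case all the differences are nonpositive, and the sum equals $(s-p_v)-(s-1)\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mat}(ii) and (iii)]
For the weight $N$ and $u\notin\rho$, the number $q(\rho,u)$ is the probability that a random basis of $M/\rho$ contains $u$. Let $\sigma\in M(k+1)$. The first sum in \eqref{e:curv} equals $r-m=s-1$, and the second is nonnegative. For each $v\in\sigma$, the inner sum of the third term is bounded by Claim \ref{c:infl}, applied to the matroid $M/(\sigma-v)$ of rank $s$. Therefore
\[
\kappa(\sigma)\ge s-1-m\sqrt s,
\]
and $\kappa(\sigma)\ge s-1-m=r-2m$ if $M$ is balanced. Part (i) shows that $\tH^k(M)=0$. By Theorem \ref{t:boch} and \eqref{e:norm} we have $\hh^k(M)\ge\min_\sigma\kappa(\sigma)/s$, which gives (ii).

If $s\ge4(m+1)^2$, then (ii) gives $\hh^k(M)\ge1/2$. Otherwise $s<4(m+1)^2\le9m^2$, and (i) gives $\hh^k(M)\ge1/(9m2^m)$.
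\end{proof}

\subsection{Upper bounds}
Let $m\mid n$. The simplex on $n$ vertices has $h^k=n/m$ (see \cite{MW} and \cite[Claim 2.4]{KM}). Hence the uniform matroid of rank $r$ on $n$ elements has $\hh^k=n/(n-m+1)$, which tends to $1$ as $n\to\infty$. So the constant $1$ in (ii) cannot be raised.

In the top dimension the exponential loss in (i) is necessary. The example below is due to Wild \cite{Wi}. We recall the argument, since it also applies to chessboard complexes. Let $\Lambda_{r,b}$ be the complete $r$-partite complex with parts of size $b$, which is a partition matroid.

\begin{prop}\label{p:wild}
Let $A=\Z_2$, $r\ge2$ and $2^{r-1}\mid b$. Then $h^{r-2}(\Lambda_{r,b})\le b/2^{r-1}$, and so $\hh^{r-2}(\Lambda_{r,b})\le r/2^{r-1}$.
\end{prop}

\begin{proof}
Label the vertices of each part by the vectors of $\F_2^{r-1}$, using all vectors equally often. Let $z$ be the indicator of the facets whose labels add up to zero. It is a polynomial of degree $r-1$ in the coordinates of the labels. Each monomial misses one of the $r$ parts, so $z=d\phi$ for some $\phi$. For every such $\phi$, each facet in $\supp z$ has a face in $\supp\phi$. An $(r-2)$-simplex lies in $b/2^{r-1}$ facets of $\supp z$. Hence $|\supp\phi|\ge2^{r-1}|\supp z|/b$. The second bound follows because $N=b$ on the $(r-2)$-simplices.
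\end{proof}

Thus the infimum of $\hh^{r-2}(M)$ over all matroids of rank $r$ lies between $r/(2^r-1)$ and $r/2^{r-1}$.

\subsection{Random subcomplexes}
Corollary \ref{c:count} extends the vanishing part of the Linial--Meshulam--Wallach theorem \cite{LiM,MW} to all matroids, up to a constant that depends on the rank.

\begin{crl}
Let $M$ have rank $r\ge2$ and $n$ elements, and let all its cocircuits have at least $g$ elements. Form $Y$ from the $(r-2)$-skeleton of $M$ by adding each basis independently with probability $p\ge r2^r(\log n)/g$. Then $\tH^{r-2}(Y;\Z_2)=0$ with probability at least $1-1/(n-1)$.
\end{crl}

\begin{proof}
The degree of an $(r-2)$-simplex is the size of a cocircuit. Modulo coboundaries there are at most $n^{(r-1)t}$ cochains of unweighted cosystolic norm $t$. By Corollary \ref{c:count}, each is a cocycle of $Y$ with probability at most $e^{-pgt/2^r}\le n^{-rt}$. Sum over $t\ge1$.
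\end{proof}

\section{Expansion of Geometric Lattices}\label{s:lat}

Let $L$ be a geometric lattice of rank $r$, and let $\overline L$ be the order complex of $L\sm\{\widehat0,\widehat1\}$. For $F\in L$ let $|F|$ be the number of atoms below $F$. An ordered basis $(x_1,\dots,x_r)$ of atoms determines the maximal chain $x_1<x_1\vee x_2<\cdots$. Let $W(\tau)$ be the number of ordered bases whose chain contains the simplex $\tau$.

\begin{theorem}\label{t:lat}
For every geometric lattice $L$ of rank $r$ and $0\le k\le r-3$,
\[
h^k(\overline L;W)\ge\Bigg(\sum_{j=0}^{k+1}(j+1)!\binom{r-k-1+2j}{2j+1}\Bigg)^{-1}.
\]
In particular $h^{r-3}(\overline L;W)\ge1/(2(r!-1))$.
\end{theorem}

\begin{proof}
We use the cone of \cite[Section 3.3]{KM}, with signs added and with a uniformly random order on the atoms. For atoms $a_0,\dots,a_j$, where $j\le r-2$, put
\[
K(a_0,\dots,a_j)=\sum_\pi\sgn(\pi)\,[a_{\pi(0)},\ a_{\pi(0)}\vee a_{\pi(1)},\ \dots,\ a_{\pi(0)}\vee\dots\vee a_{\pi(j)}].
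\]
This is barycentric subdivision followed by the join map. So $K$ is alternating and commutes with $\partial$. For $\tau=[v_0<\dots<v_k]$ put $v_{-1}=\widehat0$ and $v_{k+1}=\widehat1$, let $a_i$ be the first atom below $v_i$, and define
\[
c(\tau)=\sum_{j=0}^{k+1}(-1)^jK(a_0,\dots,a_j)*[v_j,\dots,v_k].
\]
The same formula is used in lower dimensions. In $\partial c(\tau)$, the terms that omit $a_j$ or $v_j$ from the $j$-th summand telescope to $\tau$. The terms that omit $a_i$ with $i<j$, or $v_i$ with $i>j$, add up to $-c(\partial\tau)$. Hence $c$ is a $k$-cone.

For $F\le G$ with $s=\rk G-\rk F$, let $b(F,G)$ be the number of sequences of $s$ atoms whose join with $F$ is $G$. Then $W(\tau)=\prod_{i=0}^{k+1}b(v_{i-1},v_i)$. Let $a\le G$ be an atom with $a\not\le F$. Claim \ref{c:exch}, applied to the matroid of the atoms below $G$, gives
\begin{equation}\label{e:lex}
b(F,G)\le s\,|G|\,b(F\vee a,G).
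\end{equation}

Fix $\sigma=[F_0<\dots<F_{k+1}]$, and put $F_{-1}=\widehat0$ and $F_{k+2}=\widehat1$. We bound the part of the load of $\sigma$ that comes from the $j$-th summand. If $\sigma$ occurs in that summand, then the following hold.
\begin{itemize}
\item $v_i=F_{i+1}$ for $i\ge j$.
\item $a_i\not\le v_{i-1}$ for $i\le j$, since otherwise $a_i=a_{i-1}$ and $K$ vanishes. In particular $a_0,\dots,a_j$ are independent.
\item The partial joins of some permutation of $a_0,\dots,a_j$ are $F_0,\dots,F_j$.
\end{itemize}
Thus there are at most $(j+1)!\prod_{i=0}^jb(F_{i-1},F_i)$ possible tuples $(a_0,\dots,a_j)$. Fix one of them, and fix the rank differences $s_i=\rk v_i-\rk v_{i-1}$ for $0\le i\le j$.

For a given $\tau$, the probability that $a_i$ is the first atom below $v_i$ for all $i\le j$ is $\prod_{i=0}^j|v_i|^{-1}$. By \eqref{e:lex}, the product of this probability with $W(\tau)$ is at most
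\[
\prod_{i=0}^js_i\cdot\prod_{i=0}^jb(v_{i-1}\vee a_i,v_i)\cdot\prod_{i=j+2}^{k+2}b(F_{i-1},F_i).
\]
Sum the middle product over $v_0,\dots,v_{j-1}$. By concatenation, the sum counts sequences of atoms that complete $a_0,\dots,a_j$ to a basis of $v_j=F_{j+1}$. Such a sequence, with the $a_i$ and the $s_i$, determines $v_0,\dots,v_{j-1}$. Hence the sum is at most $b(F_j,F_{j+1})$.

Put $t=\rk F_{j+1}$, so that $t\le r-k-1+j$. The $j$-th summand contributes to the load at most
\[
W(\sigma)\,(j+1)!\sum_{s_0+\dots+s_j=t}s_0\cdots s_j=W(\sigma)\,(j+1)!\binom{t+j}{2j+1}.
\]
Lemma \ref{l:cone} gives the first assertion. For $k=r-3$ the sum in the statement is $2\sum_{i=1}^{r-1}i\cdot i!=2(r!-1)$.
\end{proof}

\noindent{\bf Example.} Suppose that $|F|$ depends only on $\rk F$. This holds for homogeneous lattices, and also for lattices of Steiner systems, which need not have any nontrivial automorphism. Then $W$ is proportional to $N$. If every $(r-3)$-simplex has degree at least $g$, we get the unweighted bound $h^{r-3}(\overline L)\ge g/(2(r!-1))$. For subspace lattices this is within an absolute constant of \cite[Theorem 3.8]{KM}.

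\section{Independence, Chessboard and Matching Complexes}\label{s:ind}

In this section $w\equiv1$.

\subsection{Graphs of bounded degree}
Let $\Ind G$ be the complex of independent sets of a graph $G$. For an independent set $\sigma$, let $n_1(\sigma)$ be the number of vertices with exactly one neighbor in $\sigma$. The last sum in \eqref{e:curv} counts these vertices, so
\begin{equation}\label{e:indcurv}
\kappa(\sigma)=\deg\sigma+|\sigma|-n_1(\sigma).
\end{equation}

\begin{theorem}\label{t:ind}
Let $G$ have $n$ vertices and maximal degree $\Delta$. For $0\le k<\dim\Ind G$,
\[
h^k(\Ind G)\ge\frac n{k+2}-2\Delta.
\]
\end{theorem}

\begin{proof}
We may assume that $n>2m\Delta$. At most $|\sigma|\Delta$ vertices have a neighbor in $\sigma$, so \eqref{e:indcurv} gives $\kappa(\sigma)\ge n-2|\sigma|\Delta$. Theorem \ref{t:boch}, applied to the $k$-simplices, shows that $\tH^k(\Ind G)=0$. Applied to the $(k+1)$-simplices, it gives the bound.
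\end{proof}

The cohomology $\tH^k(\Ind G)$ vanishes for $n>2(k+1)\Delta$ (see \cite{Me}), and it does not vanish for $k+1$ disjoint copies of $K_{\Delta,\Delta}$. So Theorem \ref{t:ind} covers the whole vanishing range except for its last dimension.

\subsection{Chessboard and matching complexes}
The chessboard complex $M_{a,b}$ and the matching complex $M_n$ are the complexes of matchings in $K_{a,b}$ and in $K_n$. Bj\"orner, Lov\'asz, Vre\'cica and \v Zivaljevi\'c \cite{BLVZ} proved that they are $(\nu-2)$-connected, where respectively
\[
\nu=\min\Big\{a,\ b,\ \Big\lfloor\frac{a+b+1}3\Big\rfloor\Big\},\qquad \nu=\Big\lfloor\frac{n+1}3\Big\rfloor.
\]
All their $k$-simplices have the same degree $D$, equal to $(a-m+1)(b-m+1)$ and to $\binom{n-2m+2}2$ respectively. For $A=\Z_2$ and $D\ge1600(k+1)$, \cite[Theorem 5.3]{KM} gives
\begin{equation}\label{e:upper}
h^k\le\Big(1+50\sqrt{(k+1)/D}\Big)\frac Dm .
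\end{equation}

\begin{theorem}\label{t:chess}
Let $2\le m=k+2\le\nu$.
\begin{enumerate}
\item[(i)] We have
\begin{align*}
h^k(M_{a,b})&\ge\frac{(a-m)(b-m)}m-(a+b-2m)+1,\\
h^k(M_n)&\ge\frac{(n-2m)(n-6m-1)}{2m}+1.
\end{align*}
\item[(ii)] We have $h^k(M_n)\ge8^{-m}D/m$.
\item[(iii)] We have $h^k(M_{a,b})\ge(16^m\,m!)^{-1}D/m$. If $a,b\ge2m-1$, then $h^k(M_{a,b})\ge8^{-m}D/m$.
\end{enumerate}
\end{theorem}

Fix $\varepsilon>0$. By (i) and \eqref{e:upper}, the Cheeger constants over $\Z_2$ of large complexes have order $D/m$ when $a,b\ge(3+\varepsilon)m$, or when $n\ge(6+\varepsilon)m$. The implied constants depend only on $\varepsilon$. Moreover, $h^k=(1+o(1))D/m$ when $m=o(\min\{a,b\})$, or when $m=o(n)$.

For (ii) and (iii) we construct small cones.

\begin{claim}\label{c:small}
Let $X$ be $M_{a,b}$ or $M_n$, and let $B$ be a set of vertices of $X$ that spans at most $R$ simplices with at most $m$ vertices. Suppose that for every simplex $\rho$ disjoint from $B$ with $|\rho|<m$, the complex $X^\rho=\{\beta\subset B:\beta\cup\rho\in X\}$ is $(m-|\rho|-2)$-connected. Then $h^k(X)\ge D/(m2^mR)$.
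\end{claim}

\begin{proof}
For a simplex $\tau$ with $|\tau|<m$, let $X_\tau$ be the subcomplex induced on $B\cup\tau$. Filter it by the number of vertices outside $B$. The successive quotients are sums of the augmented chain complexes of the $X^\rho$, $\rho\subset\tau\sm B$, shifted by $|\rho|$. Hence the reduced integral homology of $X_\tau$ vanishes in dimensions up to $k$.

As $X_\tau$ increases with $\tau$, we can choose a $k$-cone inductively, taking for $c(\tau)$ a chain in $X_\tau$ with boundary $\tau-c(\partial\tau)$. Then $|\supp c(\tau)|\le2^mR$. Conjugate $c$ by a uniformly random automorphism of $X$. The automorphisms act transitively on $X(k+1)$, so all loads are equal. They are therefore at most $2^mR\,|X(k)|/|X(k+1)|=2^mRm/D$, and Lemma \ref{l:cone} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:chess}]
(i) Both complexes are independence complexes of line graphs, and $\tH^k=0$. Let $\sigma$ be a matching with $m$ edges. In $M_{a,b}$ we have $\deg\sigma=(a-m)(b-m)$ and $n_1(\sigma)=m(a+b-2m)$. In $M_n$ we have $\deg\sigma=\binom{n-2m}2$ and $n_1(\sigma)=2m(n-2m)$. Apply \eqref{e:indcurv} and Theorem \ref{t:boch}.

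(ii) Since $n\ge3m-1$, we can let $B$ consist of the edges of $m-1$ triangles and one further edge $e$, these $m$ blocks being vertex disjoint. (Decompositions into small blocks are a familiar way to prove connectivity of matching complexes; compare \cite{At}.) Then $R\le4^m$, and $X^\rho$ is the join of the complexes of edges that $\rho$ leaves free in the blocks.

If $\rho$ misses $e$, or covers exactly one vertex of some triangle, then $X^\rho$ is a cone. Otherwise one of the $2|\rho|$ endpoints of $\rho$ lies in $e$, and each triangle that $\rho$ meets contains at least two of them. So $\rho$ meets at most $|\rho|-1$ triangles. Then $X^\rho$ is the join of at least $m-|\rho|$ three-point sets, and it is $(m-|\rho|-2)$-connected. Claim \ref{c:small} gives (ii).

(iii) Let $B$ be an $a'\times b'$ sub-board with $a',b'\ge m$ and $a'+b'=3m-1$. Then $R\le8^m\,m!$. The complex $X^\rho$ is a chessboard complex that has lost at most $|\rho|$ rows and $|\rho|$ columns. Its parameter $\nu$ is at least $m-|\rho|$, so Claim \ref{c:small} applies.

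If $a,b\ge2m-1$, take instead for $B$ a matching with $2m-1$ edges. Then $R\le4^m$. Each edge of $\rho$ meets at most two edges of $B$, so $X^\rho$ is a nonempty simplex.
\end{proof}

\noindent{\bf Remark.} An exponential loss at the end of the vanishing range cannot be avoided in general. Let $b$ be a large multiple of $2^{a-1}$, and restrict the cochain $z$ of Proposition \ref{p:wild} from $\Lambda_{a,b}$ to its subcomplex $M_{a,b}$. The restriction is a nonzero coboundary, and the same count gives $h^{a-2}(M_{a,b})\le b/2^{a-1}$. Here $\nu=m=a$ and $D/m=(b-a+1)/a$.

\section{Concluding Remarks}\label{s:conc}

The vanishing theorems for matroids and geometric lattices have stable versions that require no symmetry, and positive curvature controls Cheeger constants over all coefficient groups. The following questions are not settled here.

\begin{itemize}
\item For balanced matroids, $\hh^k$ is bounded away from zero when $k+2\le(1/2-\varepsilon)r$. For general matroids we obtain this only for $k$ up to a small multiple of $\sqrt r$. Does it hold in a linear range?
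\item Theorem \ref{t:lat} weights a maximal chain by the number of bases that generate it. Is there a bound in terms of the rank when all maximal chains have equal weight? Our proof covers this only when the two weights are comparable.
\item Can the factor $m!$ in Theorem \ref{t:chess}(iii) be removed? The curvature of $M_{n,n}$ and of $M_n$ changes sign halfway through the vanishing range. We do not know whether $mh^k/D$ becomes exponentially small at the same point.
\end{itemize}

\end{document}
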